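\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Inverse scattering in periodic media]{Inverse scattering at a fixed energy for defects in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a Schr\"odinger operator in $\RR^2$ or $\RR^3$ whose potential is the sum of a known bounded periodic function and an unknown bounded defect of compact support. We prove that the defect is uniquely determined by the scattering amplitude of Bloch waves at a single energy. The energy can be any point of the spectrum outside a discrete set, and the incoming and outgoing quasimomenta can be confined to arbitrarily small pieces of the real Fermi surface. No smallness, smoothness, or symmetry is assumed. This extends to crystals the fixed energy uniqueness theorems known for the zero background.
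\end{abstract}

\subjclass[2020]{Primary: 35R30, 81U40; Secondary: 35J10, 35P25, 32C25.}
\keywords{Inverse scattering, periodic operator, Bloch wave, Fermi surface}
\maketitle

\section{Introduction}

The subject of this paper is the recovery of a localized defect in a crystal from the waves that it scatters at one energy. The model for such a result is the theorem for the equation
\begin{equation}\label{E:free}
-\Delta u+qu=\lambda u \quad\mbox{in }\RR^d,\qquad\lambda>0,
\end{equation}
where $q$ is bounded and compactly supported. Here the incident waves are the exponentials $\ee^{\ii k\cdot x}$ with $|k|^2=\lambda$, and the scattering amplitude is a function of two points of this sphere. For $d\geq3$ it determines $q$, as was shown by R.~Novikov \cite{No}, A.~Nachman \cite{Na}, and A.~Ramm \cite{Ra}. The proof has two steps. The amplitude determines the Cauchy data of all solutions of (\ref{E:free}) in a large ball, and these data determine $q$ by the theorem of J.~Sylvester and G.~Uhlmann \cite{SU,NSU}. In the plane the second step is due to A.~Bukhgeim \cite{Bu} and, for bounded potentials, to E.~Bl{\aa}sten, O.~Imanuvilov, and M.~Yamamoto \cite{BIY}.

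In a crystal, $-\Delta$ is replaced by $-\Delta+V$ with a periodic $V$, the exponentials by Bloch waves, and the sphere by the real Fermi surface. The direct scattering problem is well understood \cite{Th,BY,GN}. The inverse problem was solved on the line, using all energies, by N.~Firsova \cite{Fi} and R.~Newton \cite{Ne}. At a fixed energy, the closest results known to us concern difference operators on the square lattice and some other lattices. They are due to H.~Isozaki and H.~Morioka \cite{IM} and to K.~Ando, Isozaki, and Morioka \cite{AIM}, and they use explicit equations of the Fermi surfaces. To our knowledge, the fixed energy problem for a general periodic potential in the continuum has remained open.

We solve it in dimensions two and three (Theorem \ref{T:main}). The difficulty lies in the first of the two steps above. Besides the propagating Bloch waves, a crystal carries evanescent ones, with complex quasimomenta, and the amplitude does not record them. If some of them belonged to a component of the complex Fermi surface that is unrelated to the real one, part of the near field would be invisible from infinity. The same obstacle appears in the work of P.~Kuchment and B.~Vainberg \cite{KV} on embedded eigenvalues. It is known to be absent for certain separable potentials \cite{BKT,KV} and for difference operators on $\ZZ^d$ \cite{L1}. W.~Liu's recent theorem \cite{L2} treats continuous operators, but it concerns the Bloch variety, in which the energy varies. We have not found in print the fixed energy statement that we need (Lemma \ref{L:components}), and so we prove it in full. Our proof of this lemma does not extend to $d\geq4$.

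We pass from the Fermi surface to the near field by duality: a source that is orthogonal to sufficiently many Bloch waves can be divided by the operator after the Floquet transform. This technique comes from \cite{Ku,KV,Ku2}. In \cite{Ku2} the division is deduced, as it is here, from vanishing on a totally real part of the Fermi surface.

Section \ref{S:prelim} collects the definitions and the known facts that we use. The uniqueness theorem is stated and proved in Section \ref{S:main}, except for Lemma \ref{L:components}, whose proof occupies Section \ref{S:components}.

\section{Notation and auxiliary results}\label{S:prelim}

Let $d=2$ or $3$, let $\Gamma\subset\RR^d$ be a lattice, and let
$$
\Gamma^*=\{n\in\RR^d\,|\;n\cdot\gamma\in2\pi\ZZ\mbox{ for all }\gamma\in\Gamma\}.
$$
We fix a real $\Gamma$-periodic potential $V\in L^\infty(\RR^d)$ and an energy $\lambda\in\RR$, and put
$$
H_0=-\Delta+V,\qquad P=H_0-\lambda .
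$$
For $k\in\CC^d$ we write $k^2=k\cdot k=\sum k_j^2$, while $|k|$ is the Hermitian norm.

Write $V-\lambda=W-E$, where $E$ is a constant and $W$ has mean zero. Let $W_\beta$, $\beta\in\Gamma^*$, be the Fourier coefficients of $W$. Then $W_0=0$ and $\sum|W_\beta|^2\leq\|W\|_\infty^2$. In the Fourier basis of $L^2(\RR^d/\Gamma)$, the operator $P(k)=\ee^{-\ii k\cdot x}P\ee^{\ii k\cdot x}$ has the matrix
$$
\operatorname{diag}\big(p_n(k)\big)+(W_{l-m})_{l,m\in\Gamma^*},\qquad p_n(k)=(k+n)^2-E .
$$

\begin{definition}
A {\em Bloch wave with quasimomentum} $k$ is a solution of $P\psi=0$ such that $\ee^{-\ii k\cdot x}\psi$ is periodic. The {\em Fermi surface} $F$ is the set of those $k\in\CC^d$ for which a nonzero Bloch wave exists. A subset of the {\em real Fermi surface} $F\cap\RR^d$ is called {\em massive} if its $(d-1)$-dimensional Hausdorff measure is positive.
\end{definition}

The set $F$ is $\Gamma^*$-periodic. It is invariant under complex conjugation, since $P(k)^*=P(\bar k)$. We recall the estimate of L.~Thomas \cite{Th}: if $\gamma\in\Gamma$, $\xi\in\RR^d$, and $\xi\cdot\gamma\in\pi+2\pi\ZZ$, then $|\im p_n(\xi+\ii s\gamma)|\geq2\pi|s|$ for all $n$ and all real $s$. Hence
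\begin{equation}\label{E:Thomas}
\|P(\xi+\ii s\gamma)^{-1}\|\leq1\qquad\mbox{if }\ 2\pi|s|\geq1+\|W\|_\infty .
\end{equation}

Near any point of $\CC^d$ one can remove finitely many Fourier modes so that the remaining block of $P(k)$ is invertible. Let $\cD(k)$ be the determinant of the Schur complement of this block. It is holomorphic, and a different choice of modes multiplies it by a nonvanishing factor. Locally,
\begin{equation}\label{E:local}
F=\{\cD=0\},\qquad P(k)^{-1}=M(k)/\cD(k),
\end{equation}
with a holomorphic operator function $M$. In particular, $F$ is an analytic set of pure dimension $d-1$. By a {\em component} we always mean an irreducible component of $F$.

We call $k\in F$ {\em simple} if $\nabla\cD(k)\neq0$. A simple point lies on exactly one component, and $\ker P(k)$ is one-dimensional there. The points that are not simple form an analytic set. We will also use the fact that the real points of an analytic set of complex dimension at most $d-2$ form a set of $(d-1)$-dimensional measure zero.

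The Floquet transform
$$
\widehat f(k,x)=\sum_{\gamma\in\Gamma}f(x+\gamma)\ee^{-\ii k\cdot(x+\gamma)}
$$
turns $P$ into multiplication by $P(k)$. By \cite[Theorem 2.2.2]{Ku}, it identifies the functions $f$ such that $\ee^{s|x|}f\in L^2$ for all $s$ with the entire $L^2(\RR^d/\Gamma)$-valued functions satisfying $\widehat f(k+n)=\ee^{-\ii n\cdot x}\widehat f(k)$ for $n\in\Gamma^*$. Moreover,
\begin{equation}\label{E:Plancherel}
\|\ee^{y\cdot x}f\|^2=\mathrm{const}\int_{\RR^d/\Gamma^*}\|\widehat f(\xi+\ii y)\|^2\dd\xi,\qquad y\in\RR^d.
\end{equation}

We next describe the energies at which scattering will be considered.

\begin{definition}
The energy $\lambda$ is {\em regular} if $F\cap\RR^d$ is massive and, for every ball $D$, the operators $1_D(P\mp\ii\varepsilon)^{-1}1_D$ converge in norm as $\varepsilon\downarrow0$.
\end{definition}

All points of the spectrum of $H_0$ outside a discrete set are regular. Indeed, the second condition is the limiting absorption principle, which holds outside a discrete set of thresholds \cite{GN}. The first one holds whenever $\lambda$ is interior to the range of a band function, because the level set then separates $\RR^d$.

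At a regular energy we denote the limits by $R^\pm:L^2_{\rm comp}\to H^2_{\rm loc}$. On $L^2(D)$ they induce compact, mutually adjoint operators. One has $PR^\pm f=f$. Letting $\varepsilon\to0$ in the identity $(P\mp\ii\varepsilon)^{-1}Pg=g\pm\ii\varepsilon(P\mp\ii\varepsilon)^{-1}g$, one also gets
\begin{equation}\label{E:left}
R^\pm Pg=g\qquad\mbox{for }g\in H^2_{\rm comp}(\RR^d).
\end{equation}

The uniqueness theorem for the inverse boundary problem will be used in the following form.

\begin{lemma}[\cite{SU,NSU} for $d=3$; \cite{Bu,BIY} for $d=2$]\label{L:Calderon}
Let $D'$ be a ball and $Q_1,Q_2\in L^\infty(D')$. If the $H^1(D')$ solutions of the two equations $(-\Delta+Q_j)v=0$ have the same sets of Cauchy data on $\partial D'$, then $Q_1=Q_2$.
\end{lemma}

Finally, we need to know that an analytic set has a large projection. H.~Alexander, B.~A.~Taylor, and J.~Ullman \cite{ATU} proved the following. If an analytic subset of pure dimension one of a ball of radius $r$ contains the center, then the areas of its images under the coordinate functions, counted without multiplicity, add up to at least $\pi r^2$. Here is a consequence for surfaces.

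\begin{lemma}\label{L:projection}
There is an absolute constant $c_0>0$ with the following property. If an analytic hypersurface $X$ of a polydisc in $\CC^3$ contains the center, then the projection of $X$ to one of the three coordinate planes $\CC^2$ fills at least the fraction $c_0$ of the projection of the polydisc.
\end{lemma}

\begin{proof}
Rescale to the unit polydisc centered at $0$, and suppose that all three projections have measure at most $\varepsilon$. Let $X'=X\cap\{|k|<1/2\}$. For $a\in X'$, the slice $X\cap\{k_3=a_3\}$ contains a curve through $a$ in the ball of radius $1/2$ about $a$. Its images under $k_1$ and $k_2$ have total area at least $\pi/4$. By Fubini's theorem, the area of $k_3(X')$ is at most $8\varepsilon/\pi$. The same holds for $k_1(X')$ and $k_2(X')$. Applying \cite{ATU} to a curve in $X'$ through $0$, we get $\pi/4\leq24\varepsilon/\pi$.
\end{proof}

\section{Determination of defects by scattering amplitudes}\label{S:main}

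By a {\em defect} we mean a real function $q\in L^\infty(\RR^d)$ with compact support. Let $\lambda$ be regular. A Bloch wave $\psi$ with a real quasimomentum, incident on the defect, produces the solution $u$ of $(P+q)u=0$ defined by the Lippmann--Schwinger equation
\begin{equation}\label{E:LS}
u=\psi-R^+(qu).
\end{equation}
The amplitude of scattering into another such wave $\psi'$ is
$$
a_q(\psi,\psi')=\int_{\RR^d}qu\,\overline{\psi'}\dd x .
$$
Up to the normalization of Bloch waves, this is the kernel of $S(\lambda)-I$, where $S(\lambda)$ is the scattering matrix of the pair $H_0$, $H_0+q$ (see \cite{BY}). We can now state the main result.

\begin{theorem}\label{T:main}
Let $d=2$ or $3$, let $V\in L^\infty(\RR^d)$ be real and periodic, and let $\lambda$ be a regular energy.
\begin{enumerate}
\item For every defect $q$, equation (\ref{E:LS}) has a unique solution. Thus the amplitude $a_q$ is well defined.
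\item Let $\Sigma$ and $\Sigma'$ be massive subsets of the real Fermi surface, and let $q_1,q_2$ be defects. Suppose that
$$
a_{q_1}(\psi,\psi')=a_{q_2}(\psi,\psi')
$$
for all Bloch waves $\psi$ and $\psi'$ with quasimomenta in $\Sigma$ and $\Sigma'$, respectively. Then $q_1=q_2$.
\end{enumerate}
In particular, $S(\lambda)$ determines the defect, and no nonzero defect is transparent at the energy $\lambda$.
\end{theorem}

\begin{proof}
There are three stages. We first describe the components of $F$ (Lemma \ref{L:components}). We then find all compactly supported sources that are orthogonal to the Bloch waves over a massive set (Lemma \ref{L:division}). At the last stage we use this description twice, for $\Sigma'$ and for $\Sigma$, to recover the Cauchy data.

\begin{lemma}\label{L:components}
Let $X$ be a component of $F$. Then $X$ contains simple points, and every component is a translate of $X$ or of its complex conjugate $\overline X$ by a vector of $\Gamma^*$.
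\end{lemma}

We postpone the proof to Section \ref{S:components} and derive the division lemma.

\begin{lemma}\label{L:division}
Let $\Sigma\subset F\cap\RR^d$ be massive, and let $f\in L^2(\RR^d)$ be supported in a closed ball $D$. Suppose that $\int f\overline\psi\dd x=0$ for all Bloch waves $\psi$ with quasimomenta in $\Sigma$. Then $f=Pg$ for some $g\in H^2(\RR^d)$ supported in $D$.
\end{lemma}

\begin{proof}[Proof of the lemma]
Consider the meromorphic function $U(k)=P(k)^{-1}\widehat f(k)$. Let us show that it is entire.

By Lemma \ref{L:components}, the points of $F$ that are not simple form a set of dimension at most $d-2$. Hence there is a simple point $k^0\in\Sigma$ such that every neighborhood of $k^0$ meets $\Sigma$ in a massive set. For $k\in\Sigma$ the operator $P(k)$ is self-adjoint and $\widehat f(k)\perp\ker P(k)$, so $\widehat f(k)$ lies in the range of $P(k)$. Since $MP=\cD$ in (\ref{E:local}), the function $M\widehat f$ vanishes on $\Sigma$ near $k^0$. As $\Sigma$ is massive there, it vanishes on a whole neighborhood of $k^0$ in $F$. It is therefore divisible by $\cD$, and $U$ is holomorphic at $k^0$.

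Let $X$ be the component through $k^0$. The set $X\cap\overline X$ contains a massive set, so $X=\overline X$. The polar set of each scalar function $(U(k),v)$, $v\in L^2(\RR^d/\Gamma)$, is a union of components. None of them is a translate of $X$, because $U(k+n)=\ee^{-\ii n\cdot x}U(k)$. By Lemma \ref{L:components} there are no other components. Thus $U$ is entire, and $U=\widehat g$ with $Pg=f$ and $g\in H^2(\RR^d)$.

We now estimate the growth of $U$. Write $P(k)=(I+K(k))(1-\Delta)$. The function $K$ is a polynomial in $k$ with values in the Schatten class $\mathfrak S_4$. By the Carleman inequalities \cite[Section XI.9]{DS}, both $\det_4(I+K)$ and $\det_4(I+K)\,(I+K)^{-1}$ are entire functions of finite order.

Fix $\gamma\in\Gamma\setminus\{0\}$, a vector $\xi$ in a bounded fundamental domain of $\Gamma^*$, and a unit vector $v$. By (\ref{E:Thomas}), the determinant does not vanish identically on the line $\xi+\CC\gamma$. Hence the entire function $\varphi(z)=(U(\xi+z\gamma),v)$ is a quotient of entire functions of finite order, and so has finite order itself.

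The imaginary axis lies in a closed vertical strip of width $2\pi/|\gamma|^2$ on whose sides $(\xi+\gamma\re z)\cdot\gamma\in\pi+2\pi\ZZ$. Put $r=\max_{x\in D}|\gamma\cdot x|$. By (\ref{E:Thomas}) and the local boundedness of $U$,
$$
|\varphi(z)|\leq C\ee^{r|\im z|}
$$
on the sides of the strip and on its real section, with $C$ independent of $\xi$ and $v$. The Phragm\'en--Lindel\"of principle, applied to $\ee^{\pm\ii rz}\varphi(z)$ in the two half-strips, extends this estimate to the whole strip. Now (\ref{E:Plancherel}) gives $\|\ee^{s\gamma\cdot x}g\|\leq C\ee^{r|s|}$ for all real $s$, so $g=0$ where $|\gamma\cdot x|>r$. Letting $\gamma$ run through a basis of $\Gamma$, we see that $g$ has compact support. By unique continuation, $g=0$ outside $D$.
\end{proof}

We return to the theorem. Fix a closed ball $D$ that contains the supports of the defects.

To prove the first claim, it suffices by the Fredholm alternative to show that $u=-R^+(qu)$ implies $u=0$. Put $f=qu$. Then $\im(R^+f,f)=-\im\int q|u|^2\dd x=0$. The real Fermi surface is massive, so it contains a simple point $k^0$. Near $k^0$ the operator $P(k)$ has a simple analytic eigenvalue $\mu(k)$ with $\mu(k^0)=0$. By (\ref{E:local}), $\mu$ divides $\cD$, and so $\nabla\mu(k^0)\neq0$.

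For real $k$ near $k^0$, let $\phi_k$ be the corresponding normalized eigenfunction. Let $0\leq\chi\leq1$ be a continuous function with small support and $\chi(k^0)=1$. Then
$$
\im\big((P-\ii\varepsilon)^{-1}f,f\big)\geq\mathrm{const}\int_{\RR^d}\frac{\varepsilon\,|(\widehat f(k),\phi_k)|^2}{\mu(k)^2+\varepsilon^2}\,\chi(k)\dd k .
$$
As $\varepsilon\to0$, the integral tends to $\pi\int_{\{\mu=0\}}|(\widehat f,\phi_k)|^2\chi\,|\nabla\mu|^{-1}\dd S$, which must therefore vanish. So Lemma \ref{L:division} applies to $f$ and gives $f=Pg$ with $g$ of compact support. By (\ref{E:left}), $u=-g$. Since $(P+q)u=0$, unique continuation yields $u=0$.

We turn to the second claim. Let $\psi$ have its quasimomentum in $\Sigma$, and let $u_1,u_2$ be the solutions of (\ref{E:LS}) for $q_1,q_2$. The hypothesis says that $q_1u_1-q_2u_2$ is orthogonal to all Bloch waves over $\Sigma'$. By Lemma \ref{L:division} and (\ref{E:left}), the function
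$$
u_1-u_2=-R^+(q_1u_1-q_2u_2)
$$
is supported in $D$.

Let $D'\supset D$ be an open ball, and let $v\in H^1(D')$ be any solution of $(P+q_2)v=0$. Put $h=(q_1-q_2)v$. Since $(P+q_2)(u_1-u_2)=(q_2-q_1)u_1$, integration by parts gives $(u_1,h)=0$. In $L^2(D)$ we have $u_1=(I+R^+q_1)^{-1}\psi$. Consequently, the function
$$
f=(I+q_1R^-)^{-1}h\in L^2(D)
$$
is orthogonal to $\psi$. This holds for every Bloch wave $\psi$ over $\Sigma$. Using Lemma \ref{L:division} again, we get $f=Pg$ with $g$ supported in $D$. By (\ref{E:left}),
$$
(P+q_1)g=f+q_1R^-f=h=(P+q_1)v .
$$
Thus $v-g$ solves the equation with the defect $q_1$ and coincides with $v$ near $\partial D'$. The roles of $q_1$ and $q_2$ can be exchanged, so the two equations have the same Cauchy data on $\partial D'$. Lemma \ref{L:Calderon}, applied to $Q_j=V-\lambda+q_j$, gives $q_1=q_2$.
\end{proof}

\section{Components of the Fermi surface}\label{S:components}

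It remains to prove Lemma \ref{L:components}. For $W=0$, the Fermi surface is the union of the lattice translates of the quadric
$$
Q=\{k\in\CC^d\,|\;k^2=E\}.
$$
As in \cite{BKT,FKT}, we compare $F$ with this union far from the real space. For $T>0$ put
$$
\eta=\frac{1+4\|W\|_\infty^2}{T},\qquad S_T(k)=\{n\,|\;|p_n(k)|\leq T\},\qquad w_T(k)=\sum_{l,m\in S_T(k)}|W_{l-m}|^2 .
$$
A point $k\in Q$ with $|k|\geq T$ will be called {\em clear} if
$$
w_T(k)<\eta^2\quad\mbox{and}\quad|p_m(k)|>10\eta\ \mbox{ for all }m\neq0 .
$$
The {\em normal disc} at $k\in Q$ consists of the points $\kappa=k+z\bar k/(2|k|^2)$ with $|z|\leq3\eta$. On this disc
\begin{equation}\label{E:disc}
p_m(\kappa)=p_m(k)+z\,\frac{(k+m)\cdot\bar k}{|k|^2}+\frac{Ez^2}{4|k|^4},
\qquad|k+m|^2=|k|^2+\re p_m(k).
\end{equation}

\begin{lemma}\label{L:clear}
The following holds for all sufficiently large $T$.
\begin{enumerate}
\item If $\kappa\in F$ and $w_T(\kappa)<\eta^2$, then $|p_n(\kappa)|<2\eta$ for some $n$. If also $|\im\kappa|\geq2T$, then $\kappa+n$ lies in the normal disc at a point of $Q$.
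\item The normal disc at a clear point $k$ contains exactly one point $\Phi(k)$ of $F$, and this point is simple.
\item The map $\Phi$ sends every connected set of clear points into one component.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a finite set of modes such that $\sum_{l,m\in S}|W_{l-m}|^2<\eta^2$, and suppose that $|p_m(\kappa)|\geq T/2$ for $m\notin S$. The block of $P(\kappa)$ outside $S$ has an inverse of norm at most $4/T$. Its Schur complement is therefore
\begin{equation}\label{E:Schur}
\operatorname{diag}\big(p_m(\kappa)\big)_{m\in S}+J(\kappa),\qquad\|J(\kappa)\|\leq\eta+4\|W\|_\infty^2/T<2\eta .
\end{equation}

With $S=S_T(\kappa)$, this gives the first assertion of (1). For the second one, note that $\kappa+n$ is at distance $O(\eta/|\kappa+n|)$ from $Q$. If $k$ is a nearest point of $Q$, then $\kappa+n-k=z\bar k/(2|k|^2)$ with $z=O(\eta)$. Formula (\ref{E:disc}) with $m=0$ then shows that $|z|<3\eta$.

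To prove (2), take $S=S_T(k)$. By (\ref{E:disc}), on the normal disc $p_m$ differs from $p_m(k)$ by at most $4\eta$ if $m\in S$, and by at most $|p_m(k)|/2$ if $m\notin S$. So (\ref{E:Schur}) holds there. All diagonal entries exceed $2\eta$ in modulus on the circle $|z|=3\eta$, and their product has exactly one zero inside, counted with multiplicity. Replacing $J$ by $sJ$, $0\leq s\leq1$, and using the argument principle, we see that the same is true of the determinant of (\ref{E:Schur}).

Finally, $\Phi$ is continuous, since $F$ is closed and the point in (2) is unique. A simple point has a neighborhood that meets only one component, and (3) follows.
\end{proof}

\subsection*{The case $d=2$}
Here the argument reflects the familiar fact that the Fermi curve has two ends \cite{FKT}. Identify $\Gamma^*$ with a lattice in $\CC$, and put $a=k_1+\ii k_2$ and $b=\overline{k_1-\ii k_2}$. Then
$$
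p_n(k)=(a+n)\overline{(b+n)}-E,\qquad|a-b|=2|\im k| .
$$
Fix a large $T$. If $n\in S_T(k)$, then $|a+n|$ or $|b+n|$ is $O(1/|\im k|)$. Choose $\delta>0$ so that the discs of radius $3\delta$ about the lattice points are disjoint. For large $r$, the set
$$
\cA=\{k\in Q\,|\;|a|\geq r,\ \dist(a,\Gamma^*)\geq\delta\}
$$
is parametrized by $a$ and is connected. On it $S_T=\{0\}$, so all its points are clear. Hence $\Phi(\cA)$ lies in one component $X_0$. Conjugation of $k$ exchanges $a$ and $b$, and $\Phi(\overline{\cA})\subset\overline{X_0}$.

Let $X$ be any component. The function $\im k$ is unbounded on $X$, since otherwise the theorem of \cite{ATU} would fail in large balls. The set where both $a$ and $b$ are within $2\delta$ of $\Gamma^*$ is a union of separated compact pieces of bounded diameter. As $X$ is connected, it has points $\kappa$ outside this set with arbitrarily large $|\im\kappa|$. For them $S_T(\kappa)$ has at most one element, and so $w_T(\kappa)=0$. By Lemma \ref{L:clear}, $\kappa+n=\Phi(k)$ for some $n$ and some $k\in\cA\cup\overline{\cA}$. Thus $X+n$ is $X_0$ or $\overline{X_0}$, which proves Lemma \ref{L:components} for $d=2$.

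\subsection*{The case $d=3$}
Now a unit ball with $|\im k|$ of order $t$ can meet as many as $O(t)$ translates of $Q$. We will show that the places where they interact have small projections, so that by Lemma \ref{L:projection} no component can hide there.

Let $t$ be a large parameter, and set
$$
\theta=(\log t)^{10},\qquad T=\theta\ \mbox{ or }\ T=\theta^3 .
$$
The constants in $\lesssim$ and $O(\cdot)$ are independent of $t$. A nonzero vector $\beta\in\Gamma^*$ is {\em short} if $|\beta|\leq\theta^{20}$, and {\em long} otherwise. A {\em wall} is a plane $\beta^\perp\subset\RR^3$ with $\beta$ short. There are $O(\theta^{60})$ walls, and distinct walls meet at angles $\gtrsim\theta^{-40}$. A {\em cell} is a ball $B\subset\CC^3$ of radius $10$ whose center $\xi_0+\ii y_0$ satisfies $ct\leq|y_0|\leq3t$. Here $c$ is a small absolute constant, fixed in Step 5.

\medskip\noindent
{\bf Step 1. Intersections of quadrics in a cell.}
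Fix a cell $B$ and put $\tau=|y_0|$. Let $N$ be the set of those $n\in\Gamma^*$ for which $|p_n|\leq t$ somewhere in $B$. Separating the real and imaginary parts of $p_n$, we see that for $n\in N$ the point $\xi_0+n$ is within $O(1)$ of the circle of radius $\tau$ about the origin in the plane $y_0^\perp$. Therefore:
\begin{itemize}
\item $N$ has $O(t)$ points, and a ball of radius $r\geq1$ contains $O(r)$ of them;
\item $N-N$ contains $O(r^2)$ vectors of length at most $r$, for $r\geq1$;
\item $|p_n|+|\nabla p_n|\lesssim t$ on the concentric ball $3B$, for $n\in N$.
\end{itemize}
For distinct $l,m\in N$ and $A>0$, consider the set
$$
\cT_{lm}(A)=\{k\in B\,|\;|p_l(k)|\leq A,\ |p_m(k)|\leq A\}.
$$
Put $\beta=m-l$, $e=\beta/|\beta|$, and $\delta=A/|\beta|$. Subtracting $p_l$ from $p_m$, we get
\begin{equation}\label{E:slab}
\big|e\cdot(k+l)+|\beta|/2\big|\leq\delta\qquad\mbox{on }\cT_{lm}(A).
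\end{equation}

We claim that for a given $\beta$,
\begin{equation}\label{E:count}
\#\{l\,|\;\cT_{l,l+\beta}(A)\neq\emptyset\}\lesssim
\begin{cases}1+\delta,&|\beta|\leq\tau,\\ \sqrt t,&|\beta|>\tau,\ \delta\leq1 .\end{cases}
\end{equation}
This is trivial if $\delta\geq\tau/100$. Otherwise the imaginary part of (\ref{E:slab}) gives $|e\cdot y_0|\leq\delta+10$, so the projection of $e$ to $y_0^\perp$ has length at least $0.99$. The real part places $\xi_0+l$ within $O(1)$ of the part of the circle where $|e\cdot x+|\beta|/2|\leq\delta+O(1)$. If $|\beta|\leq\tau$, this slab cuts the circle transversally, in two arcs of length $O(1+\delta)$. If $\delta\leq1$, the arcs have length $O(\sqrt t)$ in any position. This proves (\ref{E:count}).

Let $\Pi$ be any orthogonal projection of $\CC^3$ onto a complex two-dimensional subspace, and let $|\cdot|$ also denote the measure on this subspace. Then
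\begin{equation}\label{E:tube}
|\Pi\cT_{lm}(A)|\lesssim\min(1,\delta^2).
\end{equation}
To see this, assume that $\delta\leq1$ and that the set is not empty. Choose real orthonormal coordinates with the first axis along $e$ and the second along the part of $y_0$ orthogonal to $e$. Then $\im\partial_2p_l\geq\tau$ on $3B$. Let $k,k'\in\cT_{lm}(A)$ satisfy $|k_3-k_3'|\leq\delta$. By (\ref{E:slab}), $|k_1-k_1'|\leq2\delta$. Comparing $p_l(k)$ with $p_l(k')$, we get $\tau|k_2-k_2'|\lesssim t\delta+A\lesssim t\delta$. So $\cT_{lm}(A)$ is covered by $O(\delta^{-2})$ balls of radius $O(\delta)$, which gives (\ref{E:tube}).

Summing (\ref{E:tube}), with the help of (\ref{E:count}) for $|\beta|\leq\tau$, we obtain
\begin{equation}\label{E:pairs}
\sum_{l\neq m}|\Pi\cT_{lm}(A)|\lesssim\sum_{\beta\in N-N,\ 0<|\beta|\leq\tau}\frac{A^2}{|\beta|^2}+t^2\,\frac{A^2}{t^2}\lesssim A^2\log t .
\end{equation}
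Let $\cP$ be the set of pairs $(l,m)$ with $\cT_{lm}(T)\neq\emptyset$. A pair is called short or long according to $m-l$. By (\ref{E:count}), each short $\beta$ arises from $O(T)$ pairs of $\cP$, and
\begin{equation}\label{E:long}
\sum_{(l,m)\in\cP\ {\rm long}}|W_{l-m}|^2\frac{T}{|l-m|}\lesssim T\theta^{-20}+Tt^{-1/2}\lesssim T\theta^{-20}.
\end{equation}

\medskip\noindent
{\bf Step 2. Good points.}
For $k\in B$, arrange the numbers $|p_n(k)|$, $n\in N$, in increasing order as $a_1\leq a_2\leq\dots$, and define
$$
\sigma(k)=\sum_{j\geq2}\frac1{a_j},\qquad
\rho(k)=\sum_{(l,m)\in\cP}\frac{T\,|W_{l-m}|^2}{T+|p_l(k)|+|p_m(k)|},\qquad
Z=\eta\sigma+\eta^{-2}\rho .
$$
We split $\rho=\rho_{\rm short}+\rho_{\rm long}$ according to the type of the pairs. Note that $w_T\leq3\rho$ on $B$.

Let $\varepsilon_0\leq1/100$ be a small constant, to be fixed in Step 3. We call $k\in Q$ {\em good} if $Z(k)\leq\varepsilon_0$ for some cell whose center is within distance $3$ of $k$. Good points are clear. We will use the following two facts.

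\smallskip
(a) {\em If $\kappa\in F$ is within distance $2$ of the center of a cell and $Z(\kappa)\leq\varepsilon_0/2$, then $\kappa+n=\Phi(k)$ for some $n\in\Gamma^*$ and some good $k$.}

Indeed, Lemma \ref{L:clear} provides $n$ with $|p_n(\kappa)|<2\eta$ and a point $k\in Q$ whose normal disc contains $\kappa+n$. For all other $m\in N$ we have $|p_m(\kappa)|\geq200\eta$. By (\ref{E:disc}), passing from $\kappa$ to $k-n$ changes each $p_m$, $m\in N$, by at most $4\eta$. So in the cell $B+n$ one has $Z(k)\leq\varepsilon_0$.

\smallskip
(b) {\em For every $\Pi$, the set of $k\in B$ with $\eta\sigma+\eta^{-2}\rho_{\rm long}>\varepsilon_0/4$ has a projection of measure}
\begin{equation}\label{E:bad}
O\big(T^{-2}\log^6t+T^3\theta^{-20}\big).
\end{equation}

If $a_j\geq j\eta\log^2t$ for all $j\geq2$, then $\eta\sigma\lesssim1/\log t$. Otherwise there is a power of two $K\geq2$ such that $k$ belongs to at least $K(K-1)$ of the sets $\cT_{lm}(2K\eta\log^2t)$. For a given $K$, such points have a projection of measure $O(\eta^2\log^5t)$ by (\ref{E:pairs}). There are $O(\log t)$ values of $K$, which accounts for the first term of (\ref{E:bad}).

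Next, on $B$ we have
$$
\frac{T}{T+|p_l|+|p_m|}\leq2\sum_{i\geq0}2^{-i}\,1_{\cT_{lm}(2^iT)},
$$
and (\ref{E:tube}) gives $\sum_i2^{-i}|\Pi\cT_{lm}(2^iT)|\lesssim T/|l-m|$. By (\ref{E:long}), the supremum of $\rho_{\rm long}$ over the fibers of $\Pi$ has integral $O(T\theta^{-20})$. Chebyshev's inequality yields the second term.

\medskip\noindent
{\bf Step 3. Nearby good points give the same component.}
Near a good point $k$, the quadric $Q$ is a graph over its tangent plane, with slope $O(1/t)$ over the ball of radius $10$. We use the coordinate $u\in\CC^2$ in this plane. On $Q$, the function $p_m$ coincides with the affine function $\kappa\mapsto2m\cdot\kappa+m^2$. Hence its differential in the coordinate $u$ equals
\begin{equation}\label{E:gradient}
L_m+O(|m|/t),\qquad\mbox{where }L_m\mbox{ is constant and }|L_m|\geq|m| .
\end{equation}
Indeed, $L_m$ is the restriction of $2m$ to the tangent plane, so $|L_m|^2=4(|m|^2-|m\cdot k|^2/|k|^2)$. The vectors $\re k$ and $\im k$ are orthogonal and of almost equal length, whence $|m\cdot k|^2\leq(\frac12+o(1))|m|^2|k|^2$.

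Let $k'$ be a good point with $|k-k'|\leq3$; the case $k'=k$ is allowed. In the coordinate $u$, join $k'$ by a segment to a random point, uniformly distributed in the ball of radius $4$ about $k'$. This segment stays in the cell in which $k'$ is good, and below $N$ and $Z$ refer to that cell. We claim that for $m\in N\setminus\{0\}$ and $A\geq\eta$,
\begin{equation}\label{E:hit}
\operatorname{Prob}\big(\mbox{the segment meets }\{|p_m|\leq A\}\big)\lesssim A/|p_m(k')| .
\end{equation}
We may assume that $|p_m(k')|\geq100A$. Let $v$ be a unit vector along the complex line that contains the segment. Take $C$ large. The event $|L_mv|<C|m|/t$ has probability $O(t^{-2})$, which is acceptable because $|p_m(k')|\lesssim t$. Outside this event, (\ref{E:gradient}) shows that along the line, within our ball, $p_m$ multiplies distances by a factor between $|L_mv|/2$ and $2|L_mv|$. The set $\{|p_m|\leq A\}$ on the line then has diameter at most $4A/|L_mv|$, and its distance from $k'$ is at least $|p_m(k')|/(4|L_mv|)$. So it is seen from $k'$ under an angle $O(A/|p_m(k')|)$. The direction of the segment within the line is uniformly distributed, and (\ref{E:hit}) follows.

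With $A=10\eta$, (\ref{E:hit}) shows that the second condition for a clear point fails somewhere on the segment with probability $O(\eta\sigma(k'))$. With $A=T$, it shows that the maximum of $w_T$ on the segment has expectation $O(\rho(k'))$. Altogether, the segment consists of clear points except with probability $O(Z(k'))=O(\varepsilon_0)$.

We fix $\varepsilon_0$ so small that each of $k$ and $k'$ is joined by clear segments to more than half of the unit ball about $k$. Then $k$ and $k'$ are joined by a path of clear points. By Lemma \ref{L:clear}, $\Phi(k)$ and $\Phi(k')$ lie in the same component.

\medskip\noindent
{\bf Step 4. A connected family of good points.}
Consider the part $\mathcal C=\{a\in\CC^3\,|\;a^2=0,\ ct\leq|\im a|\leq3t\}$ of the null cone. Each of its points is within $O(1/t)$ of $Q$. Put
$$
\cA=\{a\in\mathcal C\,|\;|\beta\cdot a|\geq\theta^{50}\mbox{ for all short }\beta\}.
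$$
Let $\omega(a)$ be the unit vector along $\re a\times\im a$. Then $|\beta\cdot a|=|\im a|\,|\beta\times\omega(a)|$. Every point of $\cA$ can be dilated within $\cA$ to the level $|\im a|=3t$. At this level, $\omega$ makes $\cA$ a circle bundle over the unit sphere with finitely many disjoint small caps removed. So $\cA$ is nonempty and path connected.

Call $a\in\mathcal C$ {\em admissible} if $a\in\cA$, or if the set $\cP$ of the cell centered at $a$ contains no short pairs. Let us show that there are good points within distance $1$ of any admissible $a$.

We average $Z$ over the part of $Q$ within distance $1$ of $a$. By (\ref{E:gradient}), which holds here too, the mean of $1/|p_m|$ is $O(1/|m|)$ for $m\neq0$. Hence the mean of $\sigma$ is $O(\log t)$. Since $\max(|l|,|m|)\geq|l-m|/2$, estimate (\ref{E:long}) shows that the mean of $\rho_{\rm long}$ is $O(T\theta^{-20})$. If $(l,l+\beta)\in\cP$ is short, then $a\in\cA$, and (\ref{E:slab}) gives $|\beta\cdot(a+l)|\lesssim\theta^{40}$. Thus $|l|\gtrsim\theta^{30}$, and the mean of $\rho_{\rm short}$ is $O(T^2\theta^{-30})$. It follows that the mean of $Z$ tends to zero as $t\to\infty$. So most points of this part of $Q$ are good.

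Moving along a path of admissible points in steps of length at most $1$ and using Step 3, we conclude that $\Phi$ maps all good points within distance $1$ of the path into one component. In particular, the good points within distance $1$ of $\cA$ determine one component $X_t$, and it contains simple points. This component is the same for $T=\theta$ and $T=\theta^3$. Indeed, most points near $\cA$ are good for both values, and at such points the two maps $\Phi$ agree because the normal discs are nested.

\medskip\noindent
{\bf Step 5. Every component is a translate of $X_t$ for large $t$.}
Fix a component $X$ and a point on it, and consider the polydisc of radius $t$ about this point. Its subset $\{|\im k|\leq2ct\}$ has coordinate projections of relative measure $O(c^2)$. We fix $c$ so that this is less than $c_0/2$.

If $\im k$ is within $\sqrt t$ of two distinct walls, then it is within $O(\theta^{40}\sqrt t)$ of one of $O(\theta^{120})$ lines. The set of such $k$ has coordinate projections of relative measure $o(1)$. By Lemma \ref{L:projection}, there is $k^*\in X$ such that $2ct\leq|\im k^*|\leq2t$ and $\im k^*$ is within $\sqrt t$ of at most one wall. We distinguish two cases.

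\smallskip
{\em Case 1: $X$ contains the center of a cell whose imaginary part is at distance at least $\theta^{3/2}$ from all walls.}

Take $T=\theta$. By (\ref{E:slab}), the set $\cP$ of this cell has no short pairs. The quantity (\ref{E:bad}) is $o(1)$. Lemma \ref{L:projection}, applied to the unit polydisc about the center, yields $\kappa\in X$ with $Z(\kappa)\leq\varepsilon_0/4$. By (a), $\kappa+n=\Phi(k)$ with a good $k$.

There is $a\in\mathcal C$ with $\im a=\im k$ and $|a-k|=O(1/t)$. Rotate $\re a$ about the axis $\im a$. The imaginary part does not change, so no short pairs appear and the point stays admissible. The vector $\omega(a)$ runs through a great circle, which is not covered by the small caps of Step 4. Hence this path reaches $\cA$, and $X+n=X_t$.

\smallskip
{\em Case 2: $X$ contains no such point.}

Then $\im k^*$ is within $\theta^{3/2}$ of a wall $\beta_0^\perp$ and at distance at least $\sqrt t$ from the others. Choose real orthonormal coordinates with the first axis along $\beta_0$, and consider the polydisc
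$$
G=\{k\,|\;|k_1-k_1^*|<\theta^2,\ |k_2-k_2^*|<1,\ |k_3-k_3^*|<1\}.
$$
On $X\cap G$ we have $|\im k_1|<\theta^{3/2}$. Therefore the two projections of $X\cap G$ that retain $k_1$ have relative measure $O(\theta^{-1/2})$. By Lemma \ref{L:projection}, the projection $\Pi$ to the plane $(k_2,k_3)$ satisfies
\begin{equation}\label{E:large}
|\Pi(X\cap G)|\geq c_0 .
\end{equation}

Take $T=\theta^3$. Cover $G$ by $O(\theta^4)$ unit balls centered in $G$, and consider the concentric cells. In these cells, all short pairs of $\cP$ have differences parallel to $\beta_0$. The exceptional sets of (b) for all these cells together have a projection of measure $O(\theta^4\cdot\theta^{-5})=o(1)$. We discard them.

We also discard the points of $G$ at which
\begin{equation}\label{E:discard}
|p_l|\leq\theta^{60}\quad\mbox{and}\quad|p_{l+\beta}|\leq\theta^{60}
\end{equation}
for some $l$ and some short $\beta$ parallel to $\beta_0$. At such a point $|k_1+l_1|\lesssim\theta^{60}$, as in (\ref{E:slab}), and so
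$$
|(k_2+l_2)^2+(k_3+l_3)^2|\lesssim\theta^{120}.
$$
Since $|\im(k_2,k_3)|\gtrsim t$, this inequality defines a subset of $\Pi G$ of measure $O(\theta^{240}t^{-2})$. There are $O(\theta^{24}t)$ possible pairs $(l,\beta)$, so these points also have a projection of measure $o(1)$.

By (\ref{E:large}), some $\kappa\in X\cap G$ has not been discarded. Since (\ref{E:discard}) fails at $\kappa$, we have $\rho_{\rm short}(\kappa)\lesssim T^2\theta^{-60}$. Hence $Z(\kappa)\leq\varepsilon_0/2$ in a cell centered within distance $1$ of $\kappa$. By (a), $\kappa+n=\Phi(k)$ with a good $k$, and $|p_n(\kappa)|<2\eta$.

If a short $\beta$ is parallel to $\beta_0$, then $|p_{n+\beta}(\kappa)|>\theta^{60}$, which gives $|\beta\cdot k|\geq\theta^{60}/3$. For every other short $\beta$ we have $|\beta\cdot k|\geq|\beta\cdot\im k|\gtrsim\sqrt t$. Thus $k$ is within $O(1/t)$ of $\cA$, and again $X+n=X_t$.

\smallskip
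Given two components, we choose $t$ large enough for both. Each of them is then a translate of $X_t$, which contains simple points. This proves Lemma \ref{L:components} and completes the proof of Theorem \ref{T:main}. \qed

\end{document}
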